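\documentclass[twoside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,amsfonts}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\FM}{\mathbf{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\epsilon}
\newcommand{\vth}{\vartheta}
\newcommand{\Ga}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

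\title[The planar Vlasov-Poisson-Landau system]{Global solutions to the planar Vlasov-Poisson-Landau system, uniformly in the collision frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Vlasov-Poisson-Landau system, weak collisions, stability threshold, De Giorgi iteration, interaction functional}
\subjclass[2020]{35Q83, 35Q20; 35B35, 35B40, 35B45}

\begin{abstract}
We consider the Vlasov-Poisson-Landau system with the Coulomb potential and collision frequency $0<\nu\leq 1$, in one periodic space variable and three velocity variables. We prove that smooth initial data of arbitrary amplitude and small free energy give rise to global classical solutions, which are bounded uniformly in time and in $\nu$ and converge to a Maxwellian. The smallness condition involves no derivatives and does not depend on $\nu$. Thus, in planar geometry, the Sobolev threshold $\nu^{1/3}$ of the perturbation theory is no obstruction to global regularity or to asymptotic stability.
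\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Vlasov-Poisson-Landau (VPL) system governs a plasma whose particles interact through their mean electric field and through Coulomb collisions. Classical solutions near a Maxwellian were constructed for all time by Guo \cite{Guo} on the torus, and by Duan-Yang-Zhao \cite{DYZ}, Strain-Zhu \cite{SZ} and Wang \cite{Wa} in the whole space. In these works the collision frequency $\nu$ is fixed and the collisional dissipation absorbs the nonlinear effect of the field. The admissible data therefore shrink to the Maxwellian as $\nu\to0$, while the plasmas for which the Landau operator is derived have $\nu\ll1$.

For small $\nu$, the existing theory rests on Landau damping \cite{MV}. Chaturvedi-Luk-Nguyen \cite{CLN} proved stability on $\T^3$ for Sobolev perturbations of size $\eps\nu^{1/3}$; see \cite{Be} for Fokker-Planck collisions. Bedrossian-Zhao-Zi \cite{BZZ} reached a size independent of $\nu$ for perturbations that are small in a Gevrey norm. Recently Zhao-Zi \cite{ZZ} showed that the exponent $1/3$ is sharp for this theory. They constructed solutions, depending on a single space variable, whose data have Sobolev size $\nu^{1/3}|\log\nu|^p$ and whose profiles undergo norm inflation through plasma echoes before the time $\nu^{-1/3}$. This leaves open whether solutions above the threshold remain smooth and return to equilibrium. For Fokker-Planck collisions this question is studied in \cite{Luo}. For Coulomb collisions there is no large-data regularity theory to fall back on, except in the spatially homogeneous case \cite{GS}.

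In this paper we answer the question for planar solutions, the class considered in \cite{ZZ}. Fix $L>0$, let $\T=\R/L\mathbb{Z}$, and consider
\begin{equation}\label{cp}
\left\{\begin{aligned}
&\pa_tf+\xi_1\pa_xf+E\,\pa_1f=\nu Q(f,f),\\
&E=\pa_x\phi,\qquad \pa_x^2\phi=\rho-1,\qquad \int_\T\phi\,dx=0,\\
&f(0,x,\xi)=f_0(x,\xi).
\end{aligned}\right.
\end{equation}
The unknown $f(t,x,\xi)\geq0$ is the distribution of electrons over $x\in\T$ and $\xi=(\xi_1,\bar\xi)\in\R\times\R^2$. Its density is $\rho=\int f\,d\xi$, the ions form a uniform background, and $\pa_i=\pa_{\xi_i}$. The collision operator is
\begin{equation*}
Q(f,f)=\na_\xi\cdot\int_{\R^3}B(\xi-\xi_*)\{f(\xi_*)\na f(\xi)-f(\xi)\na f(\xi_*)\}\,d\xi_*,\quad
B(z)=\frac1{|z|}\Big(I-\frac{z\otimes z}{|z|^2}\Big).
\end{equation*}

Let $\FM_{U,\theta}=(2\pi\theta)^{-3/2}e^{-|\xi-U|^2/2\theta}$ and $\FM=\FM_{0,1}$. The distance to $\FM$ will be measured by the free energy
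\begin{equation*}
\CH(t)=\iint\Big(f\log\frac f\FM-f+\FM\Big)dxd\xi+\frac12\int_\T E^2dx.
\end{equation*}
Denote by $\FM_\infty$ the Maxwellian $\FM_{U,\theta}$ having the same momentum and the same total energy $\frac12\iint|\xi|^2f+\frac12\int E^2$ as $f_0$. Finally, $\CS$ is the space of smooth functions on $\T\times\R^3$ that decay, with all their derivatives, faster than any power of $|\xi|$.

\begin{theorem}\label{thm.m}
For every $L>0$ and $K\geq1$ there is $\eps_0=\eps_0(K,L)>0$ with the following property. Let $0<\nu\leq1$, and let $0\leq f_0\in\CS$ have an everywhere positive density of mean one. Assume
\begin{equation}\label{ass}
f_0\leq K\jb{\xi}^{-2},\qquad \CH(0)\leq\eps_0.
\end{equation}

\noindent(i) The problem \eqref{cp} has a unique solution $0\leq f\in C^\infty([0,\infty);\CS)$, and
\begin{equation}\label{bd}
f(t,x,\xi)\leq\frac{3K}{1+|\bar\xi|^2+\nu\xi_1^2}\qquad\text{for all }t,x,\xi.
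\end{equation}

\noindent(ii) As $t\to\infty$, $\ \|\jb{\xi}^2(f(t)-\FM_\infty)\|_{L^1}+\|E(t)\|_{L^\infty}\to0$.

\smallskip
\noindent(iii) For every $\de>0$ there is $\tau=\tau(\de,K,L)$ such that
\begin{equation*}
\frac1{|I|}\int_I\ \inf_{U,\theta}\|f(t)-\FM_{U,\theta}\|_{L^1}\,dt\leq\de
\end{equation*}
on every interval $I\subset[0,\infty)$ of finite length $|I|\geq\tau/\nu$.
\end{theorem}

The conditions $f_0\in\CS$ and $\rho(0)>0$ are only qualitative. If $f_0=\FM+\FM^{1/2}u_0$, then $\CH(0)\leq C\|u_0\|_{L^2}^2$, so \eqref{ass} holds when $u_0$ is bounded and is small enough in $L^2$. In particular it holds on a ball of $H^3$ whose radius does not depend on $\nu$. By \eqref{bd} and Lemma \ref{lem.H} below, $f(t)$ stays close to $\FM$ in every $L^p$ with $p<\infty$, uniformly in $t$ and $\nu$. No Landau damping is used or asserted. Indeed, at $\nu=0$ such weak neighborhoods of $\FM$ contain traveling waves whose field does not decay, cf.~\cite{LZ}. Data of large amplitude and small entropy have been treated at fixed collision frequency for the cutoff Boltzmann equation \cite{DHWY} and the Vlasov-Poisson-Boltzmann system \cite{JWX}. See \cite{GGL} for De Giorgi's method near equilibrium in the homogeneous Landau equation.

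We now describe the proof. The maximum principle controls $f$ only for $t\lesssim1/\nu$. On that time scale the field acts as a drift of size $\sqrt{\eps_0}/\nu$, which we cannot exclude from emptying a region of space or from carrying a part of the plasma to very high speed. So neither the ellipticity of $Q$ nor any moment above the energy is available uniformly in $\nu$. Three arguments replace them.

First, although the diffusion may degenerate or be large at some points, it is nondegenerate for a positive fraction of the time, and bounded on average, along every trajectory. This is encoded in a small corrector $\Psi$, which we add to the barrier in a De Giorgi iteration. Second, at high speed the bulk of the plasma diffuses too weakly in the radial direction, and we recover this direction from the collisions of a level set of $f$ with itself. An idea of this kind was used by Xu \cite{Xu} for the homogeneous equation. Third, the resulting inequality fails where the level set fills a small ball of velocities. Such balls are rare because they disperse in $x$, as we show with an interaction functional of the type introduced by Bony \cite{Bo}. It is written in a modified velocity $p$ on which the field acts weakly, in the spirit of the weight $e^{\pm\phi}$ of \cite{Guo}.

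The first and third arguments use that $x$ is one-dimensional. We do not prove the corresponding statement on $\T^3$, and we obtain no rate in (ii).

Section \ref{sec2} collects properties of the collision operator and the local theory. Section \ref{sec3} contains the three arguments just described. Part (i) of Theorem \ref{thm.m} is proved in Section \ref{sec4}, and parts (ii) and (iii) in Section \ref{sec5}.

\medskip
\noindent{\bf Notations.} The positive constants $C,c$ depend only on $K$ and $L$ unless we say otherwise. We write $\jb{\xi}=(1+|\xi|^2)^{1/2}$, $\na=\na_\xi$, $z=\xi-\xi_*$ and $g_*=g(\xi_*)$. The sign $\iint$ without a measure denotes the integral over $\T\times\R^3$. We fix a radial $\chi\in C_c^\infty(B_2)$ with $\one_{B_1}\leq\chi\leq1$, and set
\begin{equation*}
\zeta(s)=\frac{s}{1+s^2},\qquad \omega(s)=s\zeta(s),\qquad \Ga[g](\xi)=\int\omega(z_1)g_*\,d\xi_*.
\end{equation*}
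Let $\ka$ be the $L$-periodic function equal to $\frac12-\frac xL$ on $(0,L)$, so that $\ka'=\de_0-\frac1L$. The operator $\pa_x^{-1}g=\ka*g$ annihilates constants and satisfies $\|\pa_x^{-1}g\|_{L^\infty}\leq\|g\|_{L^1}$. With $J=\int\xi_1f\,d\xi$ we have $E=\pa_x^{-1}\rho$ and $\pa_t\phi=-\pa_x^{-1}J$.

\section{Preliminary}\label{sec2}

Put $A=B*f$, $a=|\xi|^{-1}*f$ and $b=\na\cdot A=2\na a$. Then ${\rm tr}A=2a$ and $\na\cdot b=-8\pi f$. With
\begin{equation*}
\CT=\pa_t+\xi_1\pa_x+E\pa_1,\qquad \CL=\CT-\nu A:\na^2,
\end{equation*}
the kinetic equation reads
\begin{equation}\label{nd}
\CT f=\nu\na\cdot(A\na f-bf),\qquad\text{or equivalently}\qquad \CL f=8\pi\nu f^2.
\end{equation}
For a test function $\psi(\xi)$,
\begin{equation}\label{weak}
\int Q(f,f)\psi\,d\xi=\int f(A:\na^2\psi+2b\cdot\na\psi)\,d\xi=\int\!\!\int ff_*k_\psi\,d\xi d\xi_*,
\end{equation}
where $k_\psi=B(z):\na^2\psi-2|z|^{-3}z\cdot(\na\psi-\na\psi_*)$ obeys $|k_\psi|\leq C\|\na^2\psi\|_{L^\infty}/|z|$. Solutions in $\CS$ conserve mass, momentum and total energy, and
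\begin{equation}\label{Hth}
\frac{d\CH}{dt}=-\nu\CD,\qquad \CD=\frac12\int ff_*\,\big|B(z)^{1/2}(\na\log f-\na\log f_*)\big|^2d\xi d\xi_*dx.
\end{equation}

\begin{lemma}\label{lem.H}
If $\CH(0)\leq\eps\leq1$, then at every time
\begin{gather}
\iint\jb{\xi}^2|f-\FM|+\|(E,\phi,\pa_t\phi)\|_{L^\infty}\leq C\sqrt\eps,\label{H1}\\
\iint\jb{\xi}^2f\,\one_{\{f\geq\jb{\xi}^{-2}\}}\leq4\eps.\label{H2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\eta=f\log(f/\FM)-f+\FM$. Young's inequality gives $(f-\FM)s\leq\eta+\FM(e^s-1-s)$ for $s\in\R$. The choice $s=\frac14\sqrt\eps\jb{\xi}^2{\rm sgn}(f-\FM)$ bounds the first term of \eqref{H1}, and the others follow from it. Where $f\geq\jb{\xi}^{-2}$ we have $\log(f/\FM)-1\geq\jb{\xi}^2/4$, which gives \eqref{H2}.
\end{proof}

\begin{lemma}\label{lem.A}
Let $g=g(\xi)\geq0$.

\noindent(i) If $g\leq K'$ and $\int_{B_2}g\geq c'>0$, then for all $e\in\R^3$,
\begin{equation*}
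e\cdot(B*g)(\xi)e\geq c(K',c')\jb{\xi}^{-3}\big(|e|^2+|e\times\xi|^2\big).
\end{equation*}
(ii) If $g\leq K'\jb{\bar\xi}^{-1}$, then $|\xi|^{-1}*g\leq CK'+2\Ga[g]$.

\noindent(iii) If $g\leq K'$, then $|\xi|^{-2}*g+\int\jb{\xi_*}^{-2}g_*\,d\xi_*\leq CK'+4\Ga[g]$.
\end{lemma}

\begin{proof}
Part (i) is classical. For $|e|=1$ we have $e\cdot B(z)e=|e\times z|^2/|z|^3$, and $|e\times z|$ is the distance from $\xi_*$ to the line $\xi+\R e$. This distance is at least $c(K',c')$ for half of the mass in $B_2$, and at least $|e\times\xi|-2$ for all of it.

For (ii) and (iii), note that $2\omega(z_1)\geq\min\{1,z_1^2\}$. So it is enough to integrate each of the three kernels over the set where it exceeds $\min\{1,z_1^2\}$. The ball $|z|\leq1$ contributes at most $CK'$. On the rest of the set we integrate first in $z_1$. For the kernel $|z|^{-1}$ this gives $CK'\int_{\R^2}\jb{\bar\xi_*}^{-1}\jb{\bar z}^{-3/2}d\bar\xi_*\leq CK'$, by H\"older's inequality with exponents $\frac52,\frac53$. For the other two it gives $CK'\int_{\R^2}\jb{y}^{-3}dy$.
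\end{proof}

We shall use two interior estimates for smooth functions $g(s,y,v)$ on $Q_1$, where $Q_r=(-r^2,0]\times B_{r^3}\times B_r\subset\R^7$. Let $\tilde A$ be symmetric, $\Lambda^{-1}I\leq\tilde A\leq\Lambda I$ and $|\tilde b|,|\tilde c|\leq\Lambda$.
\begin{itemize}
\item[(R1)] \cite{GIMV} If $(\pa_s+v\cdot\na_y)g=\na_v\cdot(\tilde A\na_vg)+\tilde b\cdot\na_vg+\tilde cg$, then $\|g\|_{C^\al(Q_{1/2})}\leq C\|g\|_{L^\infty(Q_1)}$, with $\al>0$ and $C$ depending only on $\Lambda$.
\item[(R2)] \cite{IM} If $(\pa_s+v\cdot\na_y)g=\tilde A:\na_v^2g+\tilde b\cdot\na_vg+\tilde cg$ and the coefficients have $C^\al$ norm at most $\Lambda$, then $\|\na_vg\|_{L^\infty(Q_{1/2})}\leq C(\Lambda,\al)\|g\|_{L^\infty(Q_1)}$.
\end{itemize}

The next lemma adapts known arguments, cf.~\cite{HS,HST,Fl}. We include a proof because we need a continuation criterion in the presence of the field.

\begin{lemma}\label{lem.loc}
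Let $\nu>0$, and let $0\leq f_0\in\CS$ have a positive density of mean one. Then \eqref{cp} has a unique maximal solution $0\leq f\in C^\infty([0,T_*);\CS)$, and $f>0$ for $t>0$. If $T_*<\infty$, then $\jb{\xi}^2f$ is unbounded on $[0,T_*)\times\T\times\R^3$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $\nu$, $f_0$, $T_*$ and the indices. Let $\pa^\al$ denote derivatives in $(x,\xi)$, and put $\|f\|_{N,k}^2=\sum_{|\al|\leq N}\|\jb{\xi}^k\pa^\al f\|_{L^2}^2$. The coefficients generated by a function $g$ satisfy
\begin{equation}\label{coef}
\|\pa^\al A\|_{L^2_xL^\infty_\xi}+\|\pa^\al b\|_{L^2_xL^6_\xi}+\|\pa^\al E\|_{L^\infty}\leq C\|g\|_{|\al|,2},
\end{equation}
and $L^2_x$ may be replaced by $L^\infty_x$ at the cost of one derivative.

\smallskip
\noindent{\it Local existence.} Given $g\geq0$, solve the linear degenerate parabolic equation $\CL f=8\pi\nu gf$, $f(0)=f_0$, with $A$ and $E$ generated by $g$. This can be done by vanishing viscosity, using the estimates below, and $f\geq0$. Apply $\pa^\al$ and test with $\jb{\xi}^{2k}\pa^\al f$, where $k\geq2$. The terms with exactly one derivative on $A$ are absorbed by the dissipation through Oleinik's inequality \cite[Lemma 3.2.3]{SV}: $|\pa A:S|^2\leq C\|\pa^2A\|_{L^\infty}{\rm tr}(SAS)$ for $A\geq0$ and symmetric $S$. The other commutators carry at most $|\al|$ derivatives on $f$. By \eqref{coef},
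\begin{align*}
\tfrac d{dt}\|f\|_{4,k}&\leq C(1+\|g\|_{4,2})\|f\|_{4,k},\\
\tfrac d{dt}\|f\|_{N,k}&\leq C(1+\|g\|_{N-1,2})\|f\|_{N,k}+C\|f\|_{N-1,k}\|g\|_{N,2},\qquad N\geq5.
\end{align*}
For two such problems, $\frac d{dt}\|f-f'\|_{0,2}\leq C(\|f-f'\|_{0,2}+\|g-g'\|_{0,2})$, with $C$ depending on the norms $\|\cdot\|_{4,2}$. Hence the iterates are bounded in $\CS$ and converge on an interval whose length depends only on $\nu$, $L$ and $\|f_0\|_{4,2}$. The solution is unique and can be continued as long as $\|f\|_{4,2}$ is bounded.

\smallskip
\noindent{\it Positivity.} For a short time $\rho>0$, so $A$ is positive definite. A zero of the supersolution $f$ at a small time $t_1>0$ would propagate, by the strong maximum principle \cite{Bo69}, to all $\xi$ and backward along characteristics, hence to all earlier points. Thus $f(t_1)>0$. Let $a$ be bounded on $[t_1,T)$, and recall that $|E|\leq L$. Then $q=(R+C(T-t))^2-|\xi|^2$ satisfies $\CL q\leq0$ on $\{q>0\}$, for $C$ large and any $R\geq1$. The maximum principle gives
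\begin{equation}\label{low}
f\geq c_Rq\quad\text{on }[t_1,T).
\end{equation}

\smallskip
\noindent{\it Continuation.} Suppose that $T_*<\infty$ and $f\leq C\jb{\xi}^{-2}$, and let $n_k=\|\jb{\xi}^kf\|_{L^\infty}$. By \eqref{nd} and the maximum principle, $\dot n_k\leq C(1+\|a\|_{L^\infty})n_k$. Moreover $a\leq C\log(2+n_4)$. So $n_4$, $a$, $b$ and all $n_k$ are bounded up to $T_*$, and \eqref{low} holds with $T=T_*$.

We now use the change of variables of \cite{CSS}. Fix $(t_0,x_0,\xi^0)$ with $t_0$ close to $T_*$. Let $P$ be the symmetric matrix equal to $\jb{\xi^0}^{-3/2}$ along $\xi^0$ and to $\jb{\xi^0}^{-1/2}$ on its orthogonal complement. For $|\xi-\xi^0|\leq1$ we have $cP^2\leq A\leq CP^2$. The lower bound is Lemma \ref{lem.A}(i), and the upper bound follows from the rapid decay of $f$ by splitting the convolution at $|\xi_*|=|\xi|/2$. With $r=c\jb{\xi^0}^{-m}$ and $m\geq2$, the function
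\begin{equation*}
g(s,y,v)=f\big(t_0+r^2s,\ x_0+r^2s\xi^0_1+r^3(Py)_1,\ \xi^0+rPv\big)
\end{equation*}
satisfies the hypotheses of (R1), with $\tilde A=\nu P^{-1}AP^{-1}$, $\tilde b=-rP^{-1}(Ee_1+\nu b)$ and $\tilde c=8\pi\nu r^2f$, uniformly in the base point. The change of variables costs only a power of $\jb{\xi^0}$. Hence near $T_*$ the local $C^\al$ norms of $f$ in $(t,x,\xi)$ decay rapidly in $\xi$, and $A$ and $E$ are uniformly H\"older continuous. Taking $m$ larger and applying (R2), we find that $\jb{\xi}^k\na f$ is bounded up to $T_*$ for every $k$.

We finally show by induction on $N$ that $\|f\|_{N,k}\in L^\infty_t$ and $\|\na f\|_{N,k}\in L^2_t$ near $T_*$, for all $k$. The case $N=0$ is done. For $N\geq1$ and $k\geq2$, let $\gamma=1+\|f\|_{N-1,k+2}+\|\na f\|_{N-1,k+2}\in L^2_t$. If $|\al|\leq N$ and $0\neq\be\leq\al$, then each of
\begin{equation*}
\pa^\be A\,\na\pa^{\al-\be}f,\qquad \pa^\be b\,\pa^{\al-\be}f,\qquad \pa^\be E\,\pa_1\pa^{\al-\be}f
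\end{equation*}
is bounded in $\|\cdot\|_{0,k+2}$ by $C\gamma\|f\|_{N,2}$. This follows from \eqref{coef} and the pointwise bounds on $f$ and $\na f$ if $|\be|=N$, and from the $L^\infty_x$ form of \eqref{coef} and $H^1_\xi\subset L^3_\xi$ if $|\be|<N$. Since $A\geq c\jb{\xi}^{-3}I$, the divergence form in \eqref{nd} gives
\begin{equation*}
\tfrac d{dt}\|f\|_{N,k}^2+c\|\na f\|_{N,k-2}^2\leq C\gamma^2\|f\|_{N,k}^2.
\end{equation*}
This closes the induction. So $\|f\|_{4,2}$ is bounded, contrary to the maximality of $T_*$.
\end{proof}

\section{Basic Lemmas}\label{sec3}

Let $0<\nu\leq1$, and let $f$ be a solution on $[0,T]$ with $\CH(0)\leq\eps$. From now on $\eps$ is small in terms of $K$ and $L$ only. In particular $|\phi|\leq\frac1{10}$. Define
\begin{equation*}
p=\xi_1-\phi\,\zeta(\xi_1),\qquad \Theta=1+|\bar\xi|^2+\nu p^2.
\end{equation*}
Since $\CT p=E\jb{\xi_1}^{-2}-\pa_t\phi\,\zeta(\xi_1)-\phi E\zeta'(\xi_1)$, we have
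\begin{equation}\label{p}
\tfrac9{10}\leq\pa_1p\leq\tfrac{11}{10},\qquad |\CT p|+|p-\xi_1|+|\pa_1^2p|\leq C\jb{\xi_1}^{-1}.
\end{equation}
It follows that
\begin{equation}\label{Th}
\frac45\leq\frac{\Theta}{1+|\bar\xi|^2+\nu\xi_1^2}\leq\frac54,\qquad |\CT\Theta|\leq C\nu,\qquad \frac{|\na\Theta|^2}{\Theta}+|\na^2\Theta|\leq C.
\end{equation}
Throughout this section we make the {\it a priori} assumption
\begin{equation}\label{ap}
f\leq3K/\Theta\qquad\text{on }[0,T]\times\T\times\R^3.
\end{equation}
It implies $|b|\leq C(1+a)$. Set
\begin{equation*}
c_*=\inf_\xi\Ga[\chi\FM](\xi)>0,\qquad \CG=\Big\{(t,x):\ \int\chi f\,d\xi\geq\frac{c_*}2\Big\}.
\end{equation*}
On $\CG$, the matrix $A$ satisfies the lower bound of Lemma \ref{lem.A}(i).

\begin{lemma}\label{lem.cor}
There is a smooth function $\Psi(t,x,\xi_1)$ such that
\begin{equation}\label{cor}
|\Psi|+|\pa_1\Psi|+|\pa_1^2\Psi|\leq C\sqrt\eps,\qquad \CT\Psi\geq2(1+a)-C\one_\CG.
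\end{equation}
In particular, $\CL\Psi\geq1+a-C\one_\CG$.
\end{lemma}

\begin{proof}
Let $\psi=\zeta(\xi_1-\xi_{*1})\big(1-\frac4{c_*}\chi(\xi_*)\big)$ and $\Psi_0=\pa_x^{-1}\int\psi f_*\,d\xi_*$. Here $f$ may be replaced by $g=f-\FM$, so $\Psi_0$ satisfies the first bound in \eqref{cor} by \eqref{H1}. By the equation,
\begin{align*}
\CT\Psi_0={}&\int z_1\psi g_*\,d\xi_*-\frac1L\int_\T\int z_1\psi g_*\,d\xi_*dx+E\pa_1\Psi_0\\
&+\pa_x^{-1}\int\big\{Ef_*\pa_{\xi_{*1}}\psi+\nu Q(f,f)_*\psi\big\}\,d\xi_*.
\end{align*}
Every term after the first is $O(\sqrt\eps)$. This is immediate from \eqref{H1}, except for the collision term. For that term, write $n=\int|g|\,d\xi$. Since $g$ is bounded, $|\xi|^{-1}*|g|\leq Cn^{2/3}$ and $n^{5/3}\leq C\int|\xi|^2|g|\,d\xi$. Thus \eqref{weak} and $Q(\FM,\FM)=0$ give
\begin{equation*}
\Big|\int Q(f,f)_*\psi\,d\xi_*\Big|\leq C(n+n^{5/3})\leq C\int\jb{\xi}^2|g|\,d\xi,
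\end{equation*}
whose integral in $x$ is $O(\sqrt\eps)$. As $0\leq\omega\leq1$ and $\Ga[\chi\FM]\geq c_*$, we obtain
\begin{equation*}
\CT\Psi_0\geq\Ga[f]-1-\frac4{c_*}\int\chi f\,d\xi+4-C\sqrt\eps\geq\Ga[f]+\frac12-C\one_\CG.
\end{equation*}
By \eqref{ap} and Lemma \ref{lem.A}(ii), $1+a\leq C(\frac12+\Ga[f])$. So a fixed large multiple of $\Psi_0$ has the required properties.
\end{proof}

Let $I\subset[0,T]$ be an interval, and let $h\geq0$ be a $C^1$ function on $I\times\T\times\R^3$ that decays rapidly in $\xi$ together with its derivatives. We say that $h$ has {\it source} $m\geq0$ if, at each time and for every $\psi(x,\xi)$ bounded with two derivatives in $\xi$,
\begin{equation}\label{src}
\Big|\iint\psi\,\CT h\Big|\leq C\nu\iint h(1+a)\big(|\na\psi|+|\na^2\psi|\big)+\iint m|\psi|.
\end{equation}
We then set $\CN=\sup_I\iint h+\int_I\iint m$.

\begin{lemma}\label{lem.int}
Let $h$ have source $m$.

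\noindent(i) It holds that
\begin{equation}\label{int1}
\int_I\iint h(1+a)\leq C\int_I\iint h\one_\CG+C\sqrt\eps\,\CN.
\end{equation}
(ii) Let $0<r,\la\leq1$. Let $\vth:\R\to[0,1]$ satisfy $|\vth'|+|\vth''|\leq1$, and $\jb{s}^{-1}\leq\la$ on its support. Put $\Phi(s,s_*)=\zeta(\frac{s-s_*}r)\vth(s)\vth(s_*)$. Then
\begin{align}
\CB&:=\int_I\int z_1\Phi(p,p_*)\,hh_*\,d\xi d\xi_*dx\,dt\nonumber\\
&\leq C\Big\{1+(1+|I|)\Big(r+\frac\la r+\frac\nu{r^2}\Big)\Big\}\CN^2,\label{int2}
\end{align}
and the integrand of $\CB$ is nonnegative.
\end{lemma}

\begin{proof}
For (i), integrate $\frac d{dt}\iint h\Psi=\iint h\CT\Psi+\iint\Psi\CT h$ over $I$, and use \eqref{cor} and \eqref{src}.

For (ii), the sign follows from $\pa_1p>0$. Let a prime denote evaluation at a second point $(x',\xi')$, and consider
\begin{equation*}
\mathcal{J}(t)=\int\ka(x-x')\Phi(p,p')\,hh'\,dxd\xi\,dx'd\xi',\qquad |\mathcal{J}|\leq\CN^2.
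\end{equation*}
Its time derivative is the integral of
\begin{align*}
&(\xi_1-\xi_1')\Big(\de_0(x-x')-\frac1L\Big)\Phi\,hh'+\ka\,\{\pa_s\Phi\,\CT p+\pa_{s_*}\Phi\,(\CT p)'\}\,hh'\\
&\qquad+\ka\,\Phi\,\{h'\CT h+h(\CT h)'\}.
\end{align*}
The Dirac mass produces $\CB$ after integration over $I$. By \eqref{p}, on the support of $\Phi$ we have $\xi_1-\xi_1'=p-p'+O(\la)$ and $|\CT p|+|(\CT p)'|\leq C\la$. Since $|s\zeta(s/r)|\leq r$, the rest of the first line contributes at most $C|I|(r+\la/r)\CN^2$. For the second line, apply \eqref{src} in one set of variables with the other frozen. The contribution is at most
\begin{equation*}
C\CN\Big\{\frac\nu{r^2}\int_I\iint h(1+a)+\CN\Big\},
\end{equation*}
and the remaining integral is at most $C(1+|I|)\CN$ by (i).
\end{proof}

The last lemma is a Poincar\'e inequality in which one direction is supplied by the diffusion matrix of the support itself.

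\begin{lemma}\label{lem.P}
Let $D$ be a cube of side $r$ in $\R^3$, with orthogonal coordinates $(y,s)\in\R^2\times\R$ along its edges. Let $S\subset D$ with $|S|\leq\si r^3$ and $\si\leq\frac14$. If $u\in H^1(D)$ vanishes outside $S$, then
\begin{equation*}
\int_Du^2\leq Cr^2\int_D|\na_yu|^2+C\si\int_D(B*\one_S)\na u\cdot\na u.
\end{equation*}
\end{lemma}

\begin{proof}
Let $Z$ be the set of $s$ for which the slice $S_s$ has area greater than $r^2/2$. Then $d:=|Z|\leq2\si r\leq r/2$. Let $\bar u(s)$ be the mean of $u$ over the square slice of $D$. Poincar\'e's inequality in $y$, and the vanishing of $u$ on half of each slice with $s\notin Z$, give
\begin{equation*}
\int_D|u-\bar u|^2+r^2\int_{s\notin Z}\bar u^2\,ds\leq Cr^2\int_D|\na_yu|^2.
\end{equation*}
This suffices if $d=0$. Otherwise divide the range of $s$ into intervals of length between $2d$ and $4d$. At least half of each lies outside $Z$, so Poincar\'e's inequality on these intervals gives
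\begin{equation*}
r^2\int_Z\bar u^2\,ds\leq Cd^2\int_D|\pa_su|^2+Cr^2\int_{s\notin Z}\bar u^2\,ds.
\end{equation*}
For $s\in Z$, the integral over $S_s$ of the squared distance to any line is at least $cr^4$. Hence for $\xi\in D$ and $|e|=1$,
\begin{equation*}
e\cdot(B*\one_S)(\xi)e\geq cr^{-3}\int_S|e\times z|^2d\xi_*\geq c\,rd.
\end{equation*}
Since $d^2\leq2\si rd$, the lemma follows.
\end{proof}

\section{Global existence}\label{sec4}

\noindent{\bf Proof of Theorem \ref{thm.m}(i).} We claim that if $\eps=\eps_0$ is small enough, then \eqref{ass} and \eqref{ap} imply
\begin{equation}\label{imp}
f\leq2K/\Theta\qquad\text{on }[0,T]\times\T\times\R^3.
\end{equation}
By \eqref{Th}, $\Theta f\leq\frac54K$ at $t=0$, and $\|\Theta f\|_{L^\infty}$ is continuous in time. So the claim gives \eqref{imp} on $[0,T_*)$. This implies \eqref{bd}, and then $T_*=\infty$ by Lemma \ref{lem.loc}. We prove the claim in three steps.

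\medskip
\noindent{\bf Step 1.} We first localize. Fix $(t_0,x_0,\xi^0)$ with $0<t_0\leq T$, and set
\begin{equation*}
F=1/\Theta(t_0,x_0,\xi^0)\in(0,1],\qquad I=[t_0-(\nu F)^{-1},t_0]\cap[0,T].
\end{equation*}
Let $\varphi\geq0$ be smooth, with $\varphi(1)=0$ and $\varphi=1$ outside $(\frac12,2)$. For a constant $C_1$ chosen below, define on $I\times\T\times\R^3$
\begin{equation*}
w=\frac fF-\frac K{F\Theta}\Big\{\frac32+2\varphi(F\Theta)+2\nu F(t_0-t)\Big\}-C_1\nu F\big(\Psi+\|\Psi\|_{L^\infty}\big).
\end{equation*}
At the left endpoint of $I$ we have $w<0$. This follows from $\Theta f\leq\frac54K$ if the endpoint is $0$, and from \eqref{ap} otherwise. On $S_0=\{w>0\}$, \eqref{ap} and \eqref{Th} give
\begin{equation}\label{S0}
\tfrac12\leq F\Theta\leq2,\qquad \tfrac34F\leq f\leq6KF,\qquad f\geq\jb{\xi}^{-2}.
\end{equation}
Put $\Om=F\jb{\xi}$. On $S_0$ we have $F\jb{\xi}^2\geq\frac25$ and $\Om^2\leq F\jb{\xi}^2$. So \eqref{H2} and \eqref{S0} yield
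\begin{equation}\label{Om}
\sup_I\iint(1+\Om^2)\one_{S_0}\leq C\eps,\qquad \Om\leq\min\{2+|\xi_1|,\ C\nu^{-1/2}\}\quad\text{on }S_0.
\end{equation}
By \eqref{nd}, \eqref{Th} and \eqref{S0}, the operator $\CL$ applied to the first two terms of $w$ gives at most $C\nu F(1+a)$ on $S_0$. In view of Lemma \ref{lem.cor}, we can fix $C_1=C_1(K,L)$ so that
\begin{equation}\label{sub}
\CL w\leq C\nu F\one_\CG\qquad\text{on }S_0.
\end{equation}
Thus the source vanishes wherever ellipticity may fail. We shall prove that $w\leq K/4$. At $(t_0,x_0,\xi^0)$ this gives $f/F\leq\frac74K+C\sqrt\eps\leq2K$, which is \eqref{imp}.

\medskip
\noindent{\bf Step 2.} We next derive the energy inequality for the truncations. For $j\geq0$ let
\begin{equation*}
u_j=\Big(w-\frac K4(1-2^{-j})\Big)_+,\qquad S_j=\{u_j>0\},\qquad Y_j=\nu F\int_I\iint\one_\CG\one_{S_j}.
\end{equation*}
Then $u_j\leq6K$ and $\one_{S_{j+1}}\leq C4^ju_j^2$. Since $\nu F|I|\leq1$, \eqref{Om} gives $Y_{j+1}\leq Y_j\leq C\eps$. The function $h=u_j^2$ is $C^{1,1}$ and compactly supported. Integration by parts gives
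\begin{equation*}
\iint\psi\,\CT h=\nu\iint h(A:\na^2\psi+2b\cdot\na\psi)+\iint\mu\psi,\qquad \mu=\CL h-8\pi\nu fh,
\end{equation*}
so $h$ has source $|\mu|$. By \eqref{sub},
\begin{equation*}
\mu\leq C\nu F\one_\CG\one_{S_j}-2\nu A\na u_j\cdot\na u_j.
\end{equation*}
Also $\frac d{dt}\iint h=\iint\mu$, and $h$ vanishes initially. Hence the integral of $\mu_-$ over $I$ does not exceed that of $\mu_+$, and
\begin{equation}\label{en}
\CN+\nu\int_I\iint A\na u_j\cdot\na u_j\leq CY_j.
\end{equation}

\medskip
\noindent{\bf Step 3.} We show that, with $\de=1/400$,
\begin{equation}\label{rec}
Y_{j+2}\leq C16^jY_j^{1+\de}.
\end{equation}
Since $Y_0\leq C\eps$, this forces $Y_j\to0$ when $\eps$ is small. Then \eqref{en} gives $w\leq K/4$, as required.

Write $Y=Y_j$, which we may assume positive, and set
\begin{equation*}
\si=Y^{2\de},\quad \Om_1=Y^{-\frac3{10}},\quad r_1=Y^{\frac3{20}+\de},\quad \Om_2=Y^{-\frac12-2\de},\quad r_2=Y^{\frac14+2\de}.
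\end{equation*}
Note that $r_i^2\Om_i=\si$. By \eqref{Om}, the set $\{\Om>\Om_2\}$ contributes at most $C\Om_2^{-2}=CY^{1+4\de}$ to $Y_{j+2}$. It remains to treat
\begin{equation*}
R_1=S_{j+1}\cap\{\Om\leq\Om_1\},\qquad R_2=S_{j+1}\cap\{\Om_1<\Om\leq\Om_2\}.
\end{equation*}
Call $(t,x,\xi)\in R_i$ {\it dense} if the set of $\xi_*\in B_{r_i}(\xi)$ with $(t,x,\xi_*)\in S_{j+1}$ has measure at least $\si r_i^3$. Call it {\it sparse} otherwise.

\smallskip
\noindent{\it Sparse points.} Fix $(t,x)\in\CG$, and take a maximal $\frac{r_i}2$-separated family of velocities of sparse points of $R_i$. Around each member $\xi'$ place a cube $D$ of side $r_i$ with one edge parallel to $\xi'$. These cubes cover the sparse points and have bounded overlap, and $D\subset B_{r_i}(\xi')$. Let $S$ be the part of $D$ lying in $S_{j+1}$, so that $|S|\leq\si r_i^3$. Let $y$ denote the coordinates orthogonal to $\xi'$. By Lemma \ref{lem.A}(i) and \eqref{S0}, on $D$ we have
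\begin{equation*}
A\na u\cdot\na u\geq\frac c{\jb{\xi'}}|\na_yu|^2\geq\frac{cF}{\Om_i}|\na_yu|^2,\qquad A\geq\frac34F\,B*\one_S.
\end{equation*}
Lemma \ref{lem.P} with $u=u_{j+1}$ then gives
\begin{equation*}
F\int_Du_{j+1}^2\leq C\si\int_DA\na u_{j+1}\cdot\na u_{j+1}.
\end{equation*}
Sum over the cubes, integrate over $\CG$ and use \eqref{en}. The sparse points contribute at most $C4^j\si Y_{j+1}\leq C4^jY^{1+2\de}$ to $Y_{j+2}$.

\smallskip
\noindent{\it Dense points.} We apply Lemma \ref{lem.int}(ii) with $h=u_j^2$ and $r=r_i$. For $i=1$ take $\vth=1$ and $\la=1$. For $i=2$ take $\vth(s)=0$ for $|s|\leq\Om_1/4$, $\vth(s)=1$ for $|s|\geq\Om_1/2$, and $\la=4/\Om_1$. By \eqref{Om}, $|\xi_1|\geq\Om_1-2$ on $R_2$. So in both cases $\vth(p_*)=1$ whenever $\xi_*$ is within distance $1$ of the velocity of a point of $R_i$.

At a dense point, at least half of the set in the definition satisfies $|z_1|\geq\si r/20$. On that half, $z_1\Phi(p,p_*)\geq c\si^2r$ by \eqref{p}. Therefore
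\begin{equation*}
h\int z_1\Phi(p,p_*)h_*\,d\xi_*\geq c\,16^{-j}\si^3r^4
\end{equation*}
at every dense point. By \eqref{int2}, \eqref{en} and $\nu F(1+|I|)\leq2$, the dense points of $R_i$ contribute to $Y_{j+2}$ at most
\begin{equation*}
\frac{C16^j}{\si^3r_i^4}\,\nu F\,\CB\leq\frac{C16^jY^2}{\si^3r_i^4}\Big(r_i+\frac\la{r_i}+\frac\nu{r_i^2}\Big).
\end{equation*}
For $i=1$ the bracket is at most $3r_1^{-2}$, and the bound is $C16^jY^{\frac{11}{10}-12\de}$. If $R_2$ is not empty, then \eqref{Om} forces $\nu\leq C\Om_1^{-2}=CY^{3/5}$. The bracket is then at most $CY^{\frac1{20}-2\de}$, and the bound is $C16^jY^{\frac{21}{20}-16\de}$. Both exponents exceed $1+\de$. This proves \eqref{rec}, and with it Theorem \ref{thm.m}(i). \qed

\section{Large time behavior}\label{sec5}

From now on $f$ is a global solution given by part (i), so Section \ref{sec3} applies on $[0,\infty)$. We have $\frac12\frac d{dt}\iint f^2+\nu\iint A\na f\cdot\na f=4\pi\nu\iint f^3$. Together with \eqref{Hth}, this gives for every interval $I$
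\begin{equation}\label{dis}
\nu\int_0^\infty\CD\,dt\leq\eps_0,\qquad \nu\int_I\iint A\na f\cdot\na f\leq C(1+\nu|I|).
\end{equation}
We first identify the possible limits, following the compactness method of \cite{DD}.

\begin{lemma}\label{lem.c}
Let $f_n$ be time translates of such solutions, with collision frequencies $\nu_n\in(0,1]$. Suppose that $\int_0^1\CD_n\,dt\to0$ and that $\int_0^1\iint A_n\na f_n\cdot\na f_n$ is bounded. Then a subsequence converges in $L^1((0,1)\times\T\times\R^3)$ to some $\FM_{U,\theta}$ with constant $U$ and $\theta$.
\end{lemma}

\begin{proof}
The $f_n$ are bounded and have bounded energy, so a subsequence converges weakly to some $f$. Moreover $\rho_n$ is bounded in $L^\infty_tL^{5/3}_x$, and $a_n\leq C\rho_n^{2/3}$. Thus
\begin{equation*}
(\pa_t+\xi_1\pa_x)f_n=-\pa_1(E_nf_n)+\nu_n\na^2:(A_nf_n)-2\nu_n\na\cdot(b_nf_n)
\end{equation*}
is a sum of velocity derivatives of sequences bounded in $L^2_{\rm loc}$. By the averaging lemma \cite{DL1}, $\int f_n\psi\,d\xi$ converges strongly for each $\psi\in C_c^\infty(\R^3)$. Hence $E_n\to E$ strongly and $f_nf_{n*}\rightharpoonup ff_*$.

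By the Cauchy-Schwarz inequality, $Q(f_n,f_n)\to0$ in distributions, and $B(z)(\na-\na_*)(f_nf_{n*})\to0$ in distributions on $\{z\neq0\}$. So $\CT f=0$, and for a.e.\ $(t,x)$ the product $ff_*$ is invariant under rotations of $z$ with $\xi+\xi_*$ fixed. By the classical characterization of Maxwellians \cite{CIP}, $f=\rho\FM_{U,\theta}$, where $\rho\geq0$, $U$ and $\theta$ are functions of $(t,x)$.

We show that they are constant. For each $\bar\xi$, the function $f(\cdot,\bar\xi)$ is a bounded solution of $\CT g=0$ in the variables $(t,x,\xi_1)$. Since $E\in L^\infty_tW^{1,5/3}_x$, any bounded Borel function of finitely many such solutions is again a solution \cite{DL2}. For a unit vector $e\in\R^2$, the quotient $f(\cdot,e)f(\cdot,-e)/f(\cdot,0)^2$, taken to be zero where $f$ vanishes, equals $\one_{\{\rho>0\}}e^{-1/\theta}$. A solution independent of $\xi_1$ is constant. So $\rho>0$ a.e.\ and $\theta$ is constant. As $f$ is bounded, so is $\rho$, and $E$ is Lipschitz in $x$.

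Now $f$ is constant along characteristics. For a.e.\ $t_0$, there is a set of $x$ of positive measure on which $|\log\rho(t_0)|+|U(t_0)|$ is bounded. If $s=|t-t_0|>0$ is small, the position at time $t_0$ of the characteristic through $(t,x,\xi_1)$ is monotone in $\xi_1$, with slope between $s/2$ and $2s$ in modulus. It therefore falls in that set for a set of $|\xi_1|\leq2L/s$ of positive measure. For these $\xi_1$, $f(t,x,\xi_1,0)$ is bounded below, uniformly in $x$ and locally uniformly in $s$. Hence $\log\rho$ and $U$ are locally bounded, and $\CT\log f=0$.

Comparing powers of $\xi$ in this identity gives $\pa_xU=0$, $\pa_tU_2=\pa_tU_3=0$ and $\pa_tU_1+\theta\pa_x\log\rho=E$. Integrating in $x$ we get $\pa_tU_1=0$, and so $\rho=c(t)e^{\phi/\theta}$. Since $\phi$ has mean zero, $\int E^2=-\int\phi\rho\leq0$. Thus $E=0$ and $\rho=1$.

Finally, $\int\chi\FM_{U,\theta}\geq c_*-C\sqrt{\eps_0}>c_*/2$ by \eqref{H1}, so the measure of the complement of $\CG_n$ in $(0,1)\times\T$ tends to zero. By Lemma \ref{lem.A}(i), $\na f_n$ is bounded in $L^2(\CG_n\times B_R)$ for each $R$. Hence mollification in $\xi$ approximates $f_n$ on these sets uniformly in $n$. The mollified functions converge strongly, and therefore so do the $f_n$.
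\end{proof}

\noindent{\bf Proof of Theorem \ref{thm.m}(iii).} Let $\tau\geq1$, and divide $I$ into unit intervals and a remainder of length less than one. By \eqref{dis}, the fraction of unit intervals on which $\int\iint A\na f\cdot\na f>N$ or $\int\CD>\eta$ is at most $C/N+C/(\eta\tau)$. On the others, the time integral of $\inf_{U,\theta}\|f-\FM_{U,\theta}\|_{L^1}$ is at most $\de/2$ by Lemma \ref{lem.c}, provided $\eta$ is small in terms of $\de,N,K,L$. The infimum never exceeds $2L$. It suffices to choose $N$, then $\eta$, then $\tau$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{thm.m}(ii).} We must show that no energy escapes to infinite velocity. Let $q(\xi)>0$ be a weight of polynomial growth such that $(|\na q|+|\na^2q|)/q$ is bounded by an absolute constant. By \eqref{weak}, $h=qf$ has source $Ch(1+a)$. Since $\eps_0$ is small, \eqref{int1} becomes
\begin{equation}\label{int3}
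\int_I\iint h(1+a)\leq C\int_I\iint h\one_\CG+C\sup_I\iint h.
\end{equation}
In the rest of the proof, constants may also depend on $\nu$ and $f_0$. By \eqref{bd}, $f\leq C\jb{\xi}^{-2}$.

\medskip
\noindent{\bf Step 1.} We claim that
\begin{equation}\label{M5}
\iint\jb{\xi}^5f(t)\leq C(1+t).
\end{equation}
Take $h=\jb{\xi}^2f$ and $|I|=1$. By \eqref{int3}, $\CN\leq C$. Then \eqref{int2} with $r=\la=1$ and $\vth=1$ gives $\int_I\iint h\,\Ga[h]\leq C$. Since $\jb{\xi}\leq|z|+\jb{\xi_*}$, Lemma \ref{lem.A}(ii) and (iii) give
\begin{equation*}
\jb{\xi}a+\jb{\xi}^2|b|\leq C(1+\Ga[h]).
\end{equation*}
Consider the test function
\begin{equation*}
W=|\bar\xi|^5+|\xi_1|^5-5|\xi_1|^3\phi-5\xi_1|\xi_1|\,\pa_x^{-2}J.
\end{equation*}
In $\CT W$, the terms of degree four and three in $\xi_1$ cancel. Also $\pa_tJ=E\rho-\pa_x\int\xi_1^2f\,d\xi$, so $\pa_x^{-2}\pa_tJ$ is bounded. Hence $|\CT W|\leq C\jb{\xi}^2$, and \eqref{weak} gives $\frac d{dt}\iint fW\leq C\iint h(1+\Ga[h])$. Summing over unit intervals proves \eqref{M5}.

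\medskip
\noindent{\bf Step 2.} For $R\geq1$ let $\psi_R=(1+e^{R-\jb{\xi}})^{-1}$ and $h_R=\psi_Rf/\jb{\xi}$. We claim that
\begin{equation}\label{tail}
\int_T^{2T}\iint h_R\leq C\Big\{\int_T^{2T}\CD\,dt+Te^{-R}+R^{-3}\Big\}.
\end{equation}
For a smooth bounded vector field $Z(\xi,\xi_*)$ orthogonal to $z$, Young's inequality and integration by parts in \eqref{Hth} give
\begin{equation}\label{dual}
\CD\geq\int ff_*\Big\{-(\na-\na_*)\cdot Z-\frac12|z||Z|^2\Big\}\,d\xi d\xi_*dx.
\end{equation}
For a large number $N$, choose $Z=N^{-2}q(\xi)g(\xi_*)B(z)\xi_*$, where
\begin{equation*}
q=\psi_R\,\{1-\chi(\xi/N^2)\},\qquad g=\jb{\xi_*}^{-2}\chi(\xi_*/N).
\end{equation*}
Then
\begin{equation*}
-N^2(\na-\na_*)\cdot Z=q\Big\{\frac{2g}{|z|}+\na g\cdot B\xi_*+4g\frac{z\cdot\xi_*}{|z|^3}\Big\}-g\,\na q\cdot B\xi_*.
\end{equation*}
On the support, $|\xi_*|\leq2N$, $|\xi|\geq N^2$, and $|z|$ is comparable to $\jb{\xi}$. The first two terms in braces add up to at least $|z|^{-1}\{2\jb{\xi_*}^{-4}\chi(\xi_*/N)-CN^{-2}\}$. Since $q$ is radial and $B\xi=B\xi_*$, we have $g|\na q\cdot B\xi_*|\leq N^{-2}|\na q|/|z|$. Moreover $|\na q|\leq q+C_Ne^{-R}\one_{\{|\xi|\leq2N^2\}}$. The third term and $N^2|z||Z|^2$ are both bounded by $CN^{-2}q/|z|$. As $\int_{B_{2N}}f\,d\xi\leq CN$, \eqref{dual} yields
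\begin{equation*}
N^2\CD\geq\iint h_R\Big(c\one_\CG-\frac CN\Big)-C_Ne^{-R},
\end{equation*}
with $c$ and $C$ independent of $N$ and $R$. Combine this with \eqref{int3} for $h_R$ and with $\iint h_R\leq CR^{-3}$, and fix $N$ large. This proves \eqref{tail}.

\medskip
\noindent{\bf Step 3.} On $R\leq\jb{\xi}\leq2R$ we have $\jb{\xi}^2f\leq16R^3h_R$. Given $R_0,\ell\geq1$, sum \eqref{tail} over $R=2^kR_0\leq\ell T^{1/3}$, and use \eqref{M5} for larger velocities. For $T\geq2$ this gives
\begin{equation*}
\frac1T\int_T^{2T}\iint\jb{\xi}^2f\one_{\{\jb{\xi}\geq R_0\}}\leq C\Big\{\ell^3\int_T^{2T}\CD\,dt+e^{-R_0/2}+\frac{\log(\ell T)}T+\ell^{-3}\Big\}.
\end{equation*}
Let $T\to\infty$, using \eqref{dis}, and then let $\ell\to\infty$. The upper limit of the left side is at most $Ce^{-R_0/2}$.

Choose radii $R_k$, $k\geq1$, for which this upper limit is at most $8^{-k}$. By Chebyshev's inequality, there are unit intervals $I_n$ tending to infinity such that
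\begin{equation*}
\int_{I_n}\iint\jb{\xi}^2f\one_{\{\jb{\xi}\geq R_k\}}\leq2^{-k}\qquad\text{for all }k\leq n.
\end{equation*}
By \eqref{dis}, Lemma \ref{lem.c} applies on these intervals. The convergence now holds with the weight $\jb{\xi}^2$, so the conservation laws identify the limit as $\FM_\infty$.

Since $|f\log f|\leq C\jb{\xi}^2f+Ce^{-|\xi|^2/4}$, the integrals $\int_{I_n}\iint f\log f$ converge to $\iint\FM_\infty\log\FM_\infty$ along the subsequence. The entropy is monotone, so it has the same limit as $t\to\infty$. If $\theta$ is the temperature of $\FM_\infty$, the conservation laws give
\begin{equation*}
\iint f\log\frac f{\FM_\infty}+\frac1{2\theta}\int_\T E^2dx=\iint f\log f-\iint\FM_\infty\log\FM_\infty\longrightarrow0.
\end{equation*}
The proof of \eqref{H1}, with $\FM_\infty$ in place of $\FM$, now gives (ii). \qed

\end{document}
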